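\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Fits}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\PE}{\mathsf{PE}}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\lit}{\mathsf b}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
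\DeclareMathOperator{\wid}{w}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\risk}{risk}
\DeclareMathOperator{\sgn}{sgn}

\title{Solving Semirandom Planted CSPs below the $n^{k/2}$ Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm for planted $k$-ary Boolean constraint satisfaction problems (CSPs) on an \emph{arbitrary} hypergraph. For fixed $k$ and polynomially many constraints, it runs in time $n^{O(\ell)}$ and satisfies all but $O(n(n/\ell)^{k/2-1}\log n)$ of the constraints. Basu, Hsieh, Lin and Manohar reached this threshold for uniformly random hypergraphs and left the semirandom case open. For arbitrary hypergraphs, the previous algorithm needed $\widetilde O(n^{k/2})$ constraints.

The proof has two parts. The first reduces search to refutation: we use a convex relaxation to predict the planted parities, and we determine by simulation, from the hypergraph alone, which predictions can be trusted. The second strongly refutes semirandom $k$-XOR with $O(n(n/\ell)^{k/2-1})$ constraints. This removes the logarithm from the bound of Hsieh, Kothari and Mohanty, which for growing $\ell$ had been done only for random hypergraphs.
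\end{abstract}

\section{Introduction}

In a planted constraint satisfaction problem, the constraints are generated so that a hidden assignment $x^*\in\Fits^n$ satisfies them, and the task is to find a good assignment. The companion problem is refutation, where the literal negations are uniformly random and the task is to certify that no good assignment exists. For both problems, the known algorithms trade running time against the number of constraints. With arity $k$ and time $n^{O(\ell)}$, the relevant number of constraints is
\[
m_0:=n\Big(\frac n\ell\Big)^{k/2-1}.
\]
Random instances with $\widetilde O(m_0)$ constraints can be refuted in this time~\cite{RRS17}. Sum-of-Squares lower bounds match this up to logarithmic factors~\cite{KMOW17}.

For search on a \emph{random} hypergraph, Feldman, Perkins and Vempala~\cite{FPV15} treated the polynomial-time case. Basu, Hsieh, Lin and Manohar~\cite{BHLM25} then showed that $2^{O(k)}m_0\log n$ constraints suffice for every $\ell$. For noisy $k$-XOR, the logarithm has since been removed by Mao~\cite{Mao26} for small $\ell$, and by Schmidhuber and Hastings~\cite{SH26b} for $\ell\le n^{1-\Omega(1)}$. Kothari~\cite{Kot26} proved that the Sum-of-Squares relaxation is integral for even $k$, and Anderson, Manohar and Xu~\cite{AMX26} allowed adversarial literal negations. All of these results need a random or certifiably expanding hypergraph.

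In the \emph{semirandom} model the hypergraph is arbitrary, and only the negations are random. Refutation is still possible with $O(m_0\log n)$ constraints~\cite{GKM22,HKM23}. For search, Guruswami, Hsieh, Kothari and Manohar~\cite{GHKM23} satisfy a $1-o(1)$ fraction of the constraints in polynomial time once there are $\widetilde O(n^{k/2})$ of them. Obtaining the full trade-off for semirandom search is posed as an open problem in~\cite{BHLM25}; see also~\cite{BBKP26}. To our knowledge it has remained open.

\subsection{Our results}

We solve this problem, at the threshold that \cite{BHLM25} obtained for random hypergraphs. Throughout the paper, $k\ge2$ and $2k\le\ell\le n/8$, and all constants hidden in $O(\cdot)$ are absolute. We write $\odot$ for the entrywise product, and $x|_C=(x_{i_1},\dots,x_{i_k})$ for $C=(i_1,\dots,i_k)$.

\begin{definition}[Semirandom planted CSPs~\cite{GHKM23}]
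Let $P:\Fits^k\to\{0,1\}$ be a predicate and let $\cQ$ be a distribution supported on $P^{-1}(1)$. Let $x^*\in\Fits^n$, and let $\cH$ be any multiset of $m$ tuples in $[n]^k$. To sample $\Psi\sim\Psi(\cH,x^*,\cQ)$, draw an independent \emph{pattern} $y(C)\sim\cQ$ for each $C\in\cH$, set $\lit(C)=y(C)\odot x^*|_C$, and include the constraint $P(\lit(C)\odot x|_C)=1$.
\end{definition}

\begin{mtheorem}[Algorithm for semirandom planted CSPs]\label{thm:csp}
There is a randomized algorithm, running in time $2^{O(k2^k)}\poly(m)\,n^{O(\ell)}$, with the following guarantee. For every $P,\cQ,\cH$ and $x^*$, on input $\Psi\sim\Psi(\cH,x^*,\cQ)$, with probability at least $1-n^{-10}$ it outputs an assignment that violates at most
\[
2^{O(k)}\cdot n\Big(\frac n\ell\Big)^{k/2-1}\log(mn)
\]
constraints. The algorithm is not given $\cQ$.
\end{mtheorem}

Thus, for fixed $k$ and $m\le\poly(n)$, we satisfy a $1-\delta$ fraction of the constraints in time $n^{O(\ell)}$ as soon as $m\ge O(m_0\log n)/\delta$. One should not expect to satisfy every constraint in this model. The hypergraph may have a component that is a random hypergraph with far fewer than $m_0$ hyperedges, and no algorithm of this running time is known for such a component.

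\paragraph{Noisy $k$-XOR on an arbitrary hypergraph.}
Theorem~\ref{thm:csp} follows from a decoding theorem for sparse parities. For a tuple $C$, let $x_C$ be the product of the variables it lists.

\begin{definition}
Let $\cH$ be a multiset of tuples of length at most $k$. In the distribution $\LPN(\cH,x^*,\eps)$, the right-hand sides $b_C\in\Fits$, for $C\in\cH$, are independent, and $b_C=x_C^*$ with probability $1/2+\eps$.
\end{definition}

The dependence on the noise is given by the function
\[
g(\eps):=\min\{\eps^{-8},\ \eps^{-2}\log n\}.
\]

\begin{mtheorem}[Algorithm for semirandom noisy $k$-XOR]\label{thm:xor}
Let $\eps,\zeta\in(0,1/2]$. There is a randomized two-stage algorithm running in time $\poly(m)\,n^{O(\ell)}$, where $m=|\cH|$. The first stage reads only $\cH$ and outputs a set $\cB\subseteq\cH$ of discarded hyperedges. The second stage reads $b$ and outputs a sign for every $C\in\cH\setminus\cB$.

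For every $\cH$, every $x^*$ and every unknown $\eps'\in[\eps,1/2]$, if $b\sim\LPN(\cH,x^*,\eps')$, then with probability at least $1-\zeta$,
\[
|\cB|\le 2^{O(k)}\,g(\eps)\,m_0\log(m/\zeta),
\]
and the sign output for $C$ equals $x^*_C$ for all $C\in\cH\setminus\cB$.
\end{mtheorem}

Gaussian elimination then gives an assignment that agrees with $x^*$ on every parity outside $\cB$. On a random hypergraph, this leads to $x^*$ itself.

\begin{corollary}\label{cor:random}
Let $\cH$ consist of $m\ge2^{O(k)}g(\eps)\,m_0\log(n/\eps)$ independent uniform tuples from $[n]^k$, and let $b\sim\LPN(\cH,x^*,\eps)$. Then $x^*$ can be recovered, up to a global sign when $k$ is even, in time $\poly(m)\,n^{O(\ell)}$ with probability $1-1/\poly(n)$.
\end{corollary}

For $k\ge2$, this contains the noisy $k$-XOR theorem of~\cite{BHLM25}, from which their CSP theorem is derived, and it replaces their factor $\eps^{-11}$ by $g(\eps)$.

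\paragraph{Refutation without the logarithm.}
The main technical ingredient of Theorem~\ref{thm:xor} also gives a new refutation algorithm.

\begin{mtheorem}[Refuting semirandom $k$-XOR]\label{thm:refute}
Let $\theta\in(0,1/2]$. There is a randomized algorithm that reads $(\cH,b)$, runs in time $\poly(m)\,n^{O(\ell)}$, and always outputs an upper bound on $\max_x|\frac1m\sum_{C\in\cH}b_Cx_C|$. For every $\cH$ with $m\ge2^{O(k)}g(\theta)\,m_0$, if $b$ is uniformly random, then the output is at most $\theta$ with probability $1-e^{-\Omega(n)}$.
\end{mtheorem}

The previous bound for arbitrary hypergraphs and general $\ell$ was $2^{O(k)}\theta^{-4}m_0\log n$, with $\theta^{-2}$ in place of $\theta^{-4}$ for even $k$~\cite{HKM23}. For fixed $k$ and $\theta$, Theorem~\ref{thm:refute} needs $O(m_0)$ constraints, which \cite{SH26b} achieved for random hypergraphs. Our relaxation is a semidefinite program of size $\poly(m)\,n^{O(\ell)}$ that may use some monomials of degree much larger than $\ell$. We do not claim the same bound for degree-$O(\ell)$ Sum-of-Squares.

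\paragraph{The remaining logarithm.}
On a random hypergraph, in its range of parameters, \cite{SH26b} recovers $x^*$ from $O(\eps^{-2}(m_0+n\log n))$ equations. This is fewer than Corollary~\ref{cor:random} uses. We do not know whether $g(\eps)$ can be replaced by $\eps^{-2}$ in Theorem~\ref{thm:xor}. There is, however, evidence that the factor $\log(m/\zeta)$ cannot be dropped for arbitrary hypergraphs.

\begin{proposition}\label{prop:log}
Let $0<\eta\le1/3$, and let $\cH'$ consist of $R=\lfloor\log_2\frac{1-\eta}{\eta}\rfloor$ copies of each hyperedge of $\cH$. A sample from $\LPN(\cH,x^*,1/2-\eta)$ can be converted into a sample from $\LPN(\cH',x^*,1/6)$ in time polynomial in the input size and $1/\eta$, without knowing $x^*$.
\end{proposition}

Suppose Theorem~\ref{thm:xor} held at $\eps=1/6$ with $|\cB|=o(m_0\log n)$. Taking $\eta=n^{-0.01}$, we could then fit almost all planted parities of a random instance with noise rate $n^{-0.01}$ and only $o(m_0)$ equations. For fixed $k\ge3$ and $\ell$, this would be a polynomial-time algorithm for sparse LPN with $o(n^{k/2})$ equations. We know of no such algorithm.

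\section{Proof Overview}

We describe the proof of Theorem~\ref{thm:xor}, treating $k$ and $\eps$ as constants.

\subsection{Expansion and rounding: the earlier algorithms}

The algorithm of~\cite{GHKM23} decomposes the instance into expanding pieces, on each of which a semidefinite program is exact. It discards the remaining constraints and finishes with Gaussian elimination. For growing $\ell$, this route leads to a sparsification problem for Kikuchi graphs of arbitrary hypergraphs~\cite{BBKP26}.

The algorithm of~\cite{BHLM25} does not need an exact relaxation. It combines refutation with symmetrization to show that an optimal pseudo-expectation has $\pE[x_C]\approx x_C^*$ for most $C$. This step works on any hypergraph. The difficulty lies in rounding. On a random hypergraph, the low-degree moments of $\pE$ reveal $x^*$. On an arbitrary hypergraph we only obtain a linear system with a small fraction of wrong equations, and Gaussian elimination tolerates none.

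\subsection{Deciding which predictions to trust: our approach}

Suppose that any $O(m_0)$ constraints can be refuted by a convex relaxation. Then the relaxation has small Rademacher complexity, so optimizing over it on a random block of $O(m_0)$ equations predicts most of the other parities. This use of refutation goes back to Barak and Moitra~\cite{BM16}. Take $O(\log m)$ disjoint blocks and let them vote. The blocks have independent noise. Hence, if the average error probability at $C$ is bounded away from $1/2$, the vote at $C$ is correct with probability $1-1/\poly(m)$. Most $C$ are of this kind, but we must know which ones.

The key observation is that \emph{the error probability at $C$ does not depend on $x^*$}, because we can shift the instance by a random assignment. We can therefore estimate it by running the predictor on instances that we plant ourselves. We keep the hyperedges that pass this test and repeat on the others. Adding a random amount of extra noise makes a single test valid for every unknown $\eps'\ge\eps$.

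\paragraph{Removing the logarithm from refutation.}
The vote costs one logarithm. To reach the threshold of~\cite{BHLM25}, we need a refutation algorithm that costs none. The hypergraph Moore bound was recently proved in~\cite{BKNPW26} and~\cite{SH26a}. The proof of Schmidhuber and Hastings~\cite{SH26a} counts walks in the Kikuchi graph by lifting it and orienting the lifted edges. Their orientation uses the absence of short even covers to ensure that small sets of variables span few hyperedges. An arbitrary hypergraph can have small dense sets, and these can make the spectral norm large.

The sets that matter have size $O(\ell\log n)$, so each can be handled by brute force. There are too many to enumerate, but we only need those that contribute noticeably to the trace. The trace is dominated by a random walk, so we can find them by sampling $n^{O(\ell)}$ walks. We make the relaxation exact on the variables visited by each sampled walk. After removing the dense parts of these sets, we apply the orientation of~\cite{SH26a} to what remains.

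\section{Preliminaries}

Logarithms are natural unless a base is given. Repeated hyperedges are treated as distinct elements. The letter $\sigma$ denotes a vector of independent uniform signs.

In Sections~\ref{sec:xor} and~\ref{sec:refute} we assume that every hyperedge is a set of exactly $k$ variables. To arrange this, cancel repeated variables in pairs, and pad each hyperedge from a common pool of $k$ new variables with planted value $1$. This preserves the planted parities, can only increase the maximum in Theorem~\ref{thm:refute}, and changes $m_0$ by a factor $2^{O(k)}$.

We use the inequalities of Hoeffding and McDiarmid. We also use the standard bound $\E\max_{v\in V}\langle\sigma,v\rangle\le\sqrt{2h\log|V|}$ for $V\subseteq\Fits^h$. Put $\nu:=n/\ell$, so that $m_0=\ell\nu^{k/2}\ge n$.

\begin{fact}\label{fact:binom}
If $0\le a\le c\le k$ and $\ell/2+a\le h\le\ell$, then $\binom nh\big/\binom{n-c}{h-a}\le2^k\nu^a$.
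\end{fact}
\begin{proof}
In terms of falling factorials, the reciprocal is $(h)_a(n-h)_{c-a}/(n)_c\ge(\ell/2n)^a\,2^{-(c-a)}$.
\end{proof}

\subsection{Sum-of-Squares with a chosen monomial basis}

We regard polynomials as functions on $\Fits^n$.

\begin{definition}
Let $\cF$ be a set of monomials containing $1$. Then $\PE(\cF)$ is the set of linear functionals $\pE$ on polynomials such that $\pE[1]=1$ and $\pE[f^2]\ge0$ for all $f\in\operatorname{span}\cF$. The \emph{width} of a polynomial $f_\sigma$ that depends on $\sigma$ is
\[
\wid(f,\cF):=\E_\sigma\sup_{\pE\in\PE(\cF)}|\pE[f_\sigma]|.
\]
We write $\wid(\cH,\cF)$ when $f_\sigma=\sum_{C\in\cH}\sigma_Cx_C$.
\end{definition}

Evaluation at any point of the cube belongs to $\PE(\cF)$. Enlarging $\cF$ cannot increase the width. By Jensen's inequality, $\wid(\cH',\cF)\le\wid(\cH,\cF)$ whenever $\cH'\subseteq\cH$. In particular, $\wid(\cH,\cF)\ge1$ for nonempty $\cH$.

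\begin{fact}\label{fact:pe}
Let $\pE\in\PE(\cF)$.
\begin{enumerate}[(1)]
\item We have $(\pE f)^2\le\pE[f^2]$ for $f\in\operatorname{span}\cF$, and $|\pE[\chi\chi']|\le1$ for $\chi,\chi'\in\cF$.
\item If $\mathcal G\subseteq\cF$ is a group under multiplication and $f\in\operatorname{span}\mathcal G$, then $|\pE f|\le\max_x|f(x)|$.
\item Suppose $x_C\in\cF$ for all $C\in\cH$. Given $b\in\Fits^\cH$, one can deterministically compute, in time $\poly(|\cF|,m,n)$, the moments $\pE[x_C]$ of an element of $\PE(\cF)$ that maximizes $\sum_Cb_C\pE[x_C]$ to within additive error $1$.
\end{enumerate}
\end{fact}
\begin{proof}
Item (1) is Cauchy--Schwarz. For (2), the span of $\mathcal G$ is an algebra of functions on a finite set. By interpolation it contains the square roots of the nonnegative functions $\max|f|\pm f$. For (3), the feasible vectors of nonconstant moments $\pE[\chi\chi']$ form a convex body in a cube, cut out by one semidefinite constraint. By diagonal dominance, this body contains the ball of radius $1/|\cF|$ around the origin. Apply the ellipsoid method~\cite{GLS88}, and shrink its answer slightly towards the origin to make it feasible.
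\end{proof}

\section{From Planted CSPs to Noisy \texorpdfstring{$k$}{k}-XOR}

In this section we deduce Theorem~\ref{thm:csp} from Theorem~\ref{thm:xor}. As in~\cite{FPV15,GHKM23}, a biased parity of $\cQ$ gives a noisy XOR instance. We use this reduction adaptively: after decoding one parity of the patterns, we split the constraints by its value and condition $\cQ$. All biases then stay at least $2^{-k}$, whatever $\cQ$ is.

A \emph{parity tree} is a binary tree with a set $F_v\subseteq\Fits^k$ at each node, where the root has the whole cube. An internal node $v$ carries a sign $\tau_v$ and a set $S_v\subseteq[k]$ such that $y_{S_v}=\prod_{j\in S_v}y_j$ is not constant on $F_v$. Its children have the sets $F_v\cap\{y_{S_v}=1\}$ and $F_v\cap\{y_{S_v}=-1\}$. Each split halves $F_v$. So there are fewer than $2^k$ internal nodes, and there are $2^{O(k2^k)}$ parity trees.

\begin{lemma}\label{lem:tree}
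For every $P$ and $\cQ$ there is a parity tree such that:
\begin{enumerate}[(1)]
\item each leaf has $\cQ(F_v)=0$ or $F_v\subseteq P^{-1}(1)$;
\item each internal node has $\cQ(F_v)>0$ and $\E_{y\sim\cQ}[\tau_vy_{S_v}\mid y\in F_v]\ge2^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Grow the tree from the root. If a node $v$ fails (1), then $\cQ(F_v)>0$ and some $y^0\in F_v$ has $\cQ(y^0)=0$. Hence
\[
0=2^k\Pr[y=y^0\mid y\in F_v]=\sum_{S\subseteq[k]}y^0_S\,\E[y_S\mid y\in F_v].
\]
Each parity that is constant on $F_v$, including the empty one, contributes $1$. So some nonconstant parity has conditional mean at least $2^{-k}$ in absolute value. Split on it, and let $\tau_v$ be the sign of that mean.
\end{proof}

For $C=(i_1,\dots,i_k)$, write $C|_S=(i_j:j\in S)$.

\begin{algorithm}[Solving semirandom planted CSPs]
For every parity tree, do the following. Return the best assignment found, or an arbitrary one if none is found.
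\begin{enumerate}[(1)]
\item Place all constraints at the root, and process the internal nodes from the top down. Let $\cH_v$ be the constraints that reach $v$.
\item At $v$, apply Theorem~\ref{thm:xor}, with $\eps=2^{-k-1}$ and $\zeta=2^{-k}n^{-10}$, to the tuples $C|_{S_v}$ with right-hand sides $\tau_v\lit(C)_{S_v}$, for $C\in\cH_v$.
\item For each $C$ that is not discarded, let $c$ be the decoded sign. Record the equation $x_{C|_{S_v}}=c$, and send $C$ to the child on which $y_{S_v}=c\cdot\lit(C)_{S_v}$.
\item Solve all recorded equations by Gaussian elimination, if they are consistent.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:csp} from Theorem~\ref{thm:xor}]
Consider the tree of Lemma~\ref{lem:tree}. Define an ideal execution in which Step (3) always uses the true value $c=x^*_{C|_{S_v}}$. It routes each $C$ according to $y(C)_{S_v}$.

In the ideal execution, conditioned on $\cH_v$, the patterns $y(C)$ for $C\in\cH_v$ are independent samples from $\cQ$ conditioned on $F_v$. This follows by induction down the tree. Given $\cH_v$, the discarded set is independent of the patterns, because the first stage of Theorem~\ref{thm:xor} reads only the hypergraph. Routing then reveals only $y(C)_{S_v}$ for each remaining $C$.

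Since $\tau_v\lit(C)_{S_v}=\tau_vy(C)_{S_v}\cdot x^*_{C|_{S_v}}$, the instance at $v$ is a noisy XOR instance with $\eps'\ge2^{-k-1}$. So with probability at least $1-2^k\zeta$, every call in the ideal execution succeeds. In that case the real execution coincides with it.

The recorded equations are then satisfied by $x^*$. Let $x$ be any solution. If $C$ reaches a leaf $v$, then $\lit(C)\odot x|_C$ agrees with $y(C)$ on all parities along the path to $v$, so it lies in $F_v$. Also $\cQ(F_v)>0$, because $y(C)\in F_v$. Hence $F_v\subseteq P^{-1}(1)$, and $x$ satisfies $C$. Only discarded constraints can be violated, and there are at most $2^k\cdot2^{O(k)}m_0\log(m/\zeta)=2^{O(k)}m_0\log(mn)$ of them.
\end{proof}

\section{Solving Noisy \texorpdfstring{$k$}{k}-XOR}\label{sec:xor}

We prove Theorem~\ref{thm:xor} from the following lemma, which is proved in Section~\ref{sec:refute}.

\begin{lemma}[A relaxation of small width]\label{lem:relax}
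There is an absolute constant $c_0$ with the following property. Let $\theta\in(0,1/2]$, and let $\cH$ have $m\ge2^{c_0k}g(\theta)\,m_0$ hyperedges. In time $\poly(m)\,n^{O(\ell)}$ one can sample a set of monomials $\cF\supseteq\{1\}\cup\{x_C:C\in\cH\}$ such that $\E_\cF\wid(\cH,\cF)\le\theta m$.
\end{lemma}

For the rest of this section, set
\[
\theta=\eps/2000,\qquad s=\lceil2^{c_0k}g(\theta)m_0\rceil,\qquad K=\lceil8\log(3m/\zeta)\rceil+1,\qquad J=\lceil\log_2(1/\eps)\rceil.
\]
We say that the right-hand sides have \emph{bias} $\rho$ if $b\sim\LPN(\cH,x^*,\rho/2)$.

A \emph{design} on a set of $sK$ hyperedges is sampled as follows. Arrange the hyperedges in an $s\times K$ array, and permute each row uniformly and independently. Call the resulting columns $A_1,\dots,A_K$. For each ordered pair $i\ne j$, apply Lemma~\ref{lem:relax} to $A_i\cup A_j$, listed in the order inherited from $\cH$, and call the result $\cF_{ij}$.

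\begin{algorithm}[The votes of column $i$ on column $j$]\label{alg:vote}\mbox{}
\begin{enumerate}[(1)]
\item Draw $z\in\Fits^n$ and $\gamma\in[1/2,1]$ uniformly.\footnote{We allow the algorithm to sample real numbers. Truncating them to polynomially many bits changes the output distribution by an exponentially small amount.} For $C\in A_i$, draw independent signs $\eta_C$ of mean $\gamma$, and put $b'_C=b_Cz_C\eta_C$.
\item Use Fact~\ref{fact:pe}(3) to find $\pE\in\PE(\cF_{ij})$ that nearly maximizes $\sum_{C\in A_i}b'_C\pE[x_C]$.
\item For each $C\in A_j$, output the vote $V_{i,C}=z_C\pE[x_C]\in[-1,1]$.
\end{enumerate}
\end{algorithm}

Each pair $(i,j)$ uses fresh randomness. For a fixed design and $C\in A_j$, define
\[
\Err_C(\rho):=\frac1{K-1}\sum_{i\ne j}\E[1-x^*_CV_{i,C}],\qquad \risk(C):=\sum_{a=0}^J\Err_C(2^{-a}).
\]
The expectation is over right-hand sides of bias $\rho$ and the coins of Algorithm~\ref{alg:vote}. The next two lemmas are proved in Sections~\ref{sec:risk} and~\ref{sec:predict}.

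\begin{lemma}[The risk controls the error]\label{lem:risk}
For every design, $\Err_C(\rho)$ does not depend on $x^*$. Moreover, $\Err_C(\rho)\le2\risk(C)$ for all $\rho\in[\eps,1]$.
\end{lemma}

\begin{lemma}[Some hyperedge has small risk]\label{lem:predict}
For any set of $sK$ hyperedges, with probability at least $1/2$ over the design, one of them has $\risk(C)\le3/20$.
\end{lemma}

\begin{algorithm}[Decoding a semirandom noisy XOR system]\mbox{}
\begin{description}
\item[Stage 1.] Set $\cB=\cH$. While $|\cB|\ge sK$, and for at most $R_0=\lceil8(m+\log(3/\zeta))\rceil$ rounds:
\begin{enumerate}[(a)]
\item Sample a design on any $sK$ hyperedges of $\cB$.
\item Estimate the risk of each of them to within $1/20$, by running Algorithm~\ref{alg:vote} on simulated right-hand sides with the all-ones planted assignment.
\item Remove from $\cB$ each $C$ whose estimate is at most $1/5$, and store this design with it.
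\end{enumerate}
\item[Stage 2.] For each $C\notin\cB$, take its stored design, in which $C\in A_j$, say. Run Algorithm~\ref{alg:vote} on the actual right-hand sides, and output the sign of $\sum_{i\ne j}V_{i,C}$.
\end{description}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:xor}]
If $m<sK$, the algorithm returns $\cB=\cH$ immediately. Otherwise $1/\eps$ and $\log(1/\zeta)$ are at most $m$. By Lemma~\ref{lem:risk}, the simulations in Step (b) give unbiased estimates. By Hoeffding's inequality, $\poly(m)$ repetitions make all estimates in all rounds accurate, except with probability $\zeta/3$. The running time is therefore $\poly(m)\,n^{O(\ell)}$.

Call a round \emph{good} if its design contains a hyperedge of risk at most $3/20$. By Lemma~\ref{lem:predict}, each round is good with probability at least $1/2$, conditioned on the past. So the probability that $R_0$ rounds take place and at most $m$ of them are good is at most $\exp(-2(3/8)^2R_0)\le\zeta/3$. When the estimates are accurate, every good round removes a hyperedge. Outside the two failure events, Stage 1 therefore ends with
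\[
|\cB|<sK=2^{O(k)}g(\eps)\,m_0\log(m/\zeta),
\]
and every removed hyperedge has risk at most $1/4$ in its stored design.

Condition on such an outcome of Stage 1. This does not affect the distribution of $b$, which has not been read. Let $C\notin\cB$. By Lemma~\ref{lem:risk}, $\Err_C(2\eps')\le1/2$. Thus the $K-1$ variables $x_C^*V_{i,C}\in[-1,1]$ have average mean at least $1/2$. They are independent, since they use disjoint sets of right-hand sides and fresh coins. By Hoeffding's inequality, their sum is positive except with probability $e^{-(K-1)/8}\le\zeta/(3m)$. A union bound over $C$ finishes the proof.
\end{proof}

\subsection{Simulating the error: proof of Lemma~\ref{lem:risk}}\label{sec:risk}

\begin{proof}
In Algorithm~\ref{alg:vote}, put $y=x^*\odot z$, which is uniform in $\Fits^n$. Conditioned on $\gamma\rho=u$, we have $b'_C=y_C\xi_C$, where the $\xi_C$ are independent signs of mean $u$, independent of $y$. Also $x^*_CV_{i,C}=y_C\pE[x_C]$, and $\pE$ is a function of $b'$ and the design. Hence
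\[
\err_C(u):=\frac1{K-1}\sum_{i\ne j}\E[1-x^*_CV_{i,C}\mid\gamma\rho=u]\ \ge\ 0
\]
depends only on $C$, $u$ and the design. We have
\begin{equation}\label{eq:average}
\Err_C(\rho)=\frac2\rho\int_{\rho/2}^\rho\err_C(u)\,du,
\end{equation}
which proves the first claim. For $\rho\in[\eps,1]$, choose $0\le a<J$ with $2^{-a-1}\le\rho\le2^{-a}$. Then
\[
\Err_C(\rho)\le2^{a+2}\int_{2^{-a-2}}^{2^{-a}}\err_C(u)\,du=2\Err_C(2^{-a})+\Err_C(2^{-a-1})\le2\risk(C).\qedhere
\]
\end{proof}

\subsection{Predicting most parities: proof of Lemma~\ref{lem:predict}}\label{sec:predict}

\begin{proof}
Fix $i\ne j$ and $u\in(0,1]$, and keep the notation $y,\xi$ of the previous proof. Condition on $y$, on the unordered pair $\{C_h,C'_h\}$ that occupies columns $i$ and $j$ in each row $h$, and on $\cF_{ij}$. Which member of each pair lies in column $i$ is still decided by independent fair coins, because $\cF_{ij}$ was sampled from the union of the two columns alone. Let $w=\wid(A_i\cup A_j,\cF_{ij})\ge1$. For $\pE\in\PE(\cF_{ij})$, write $p_C=y_C\pE[x_C]$. All suprema below are over $\PE(\cF_{ij})$.

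\emph{Error on column $i$.} Compare the computed $\pE$ with evaluation at $y$. This gives $\sum_{C\in A_i}\xi_C(1-p_C)\le1$, and so
\[
u\sum_{C\in A_i}(1-p_C)\le1-\sum_{C\in A_i}(\xi_C-u)+\sup\sum_{C\in A_i}(\xi_C-u)p_C.
\]
The middle term has mean zero. Let $\xi'$ be an independent copy of $\xi$. By Jensen's inequality, the last term has mean at most $\E\sup\sum_{C\in A_i}(\xi_C-\xi'_C)p_C$. Each $(\xi_C-\xi_C')/2$ is a uniform sign times an independent $\{0,1\}$-valued variable, so this is at most $2w$. Therefore $\E\sum_{C\in A_i}(1-p_C)\le(1+2w)/u$.

\emph{Error on column $j$.} We have $\sum_{C\in A_i}p_C-\sum_{C\in A_j}p_C=\sum_{h=1}^s\sigma_h(p_{C_h}-p_{C'_h})$, where $\sigma$ records the fair coins. The supremum of this expression has mean at most $2w$. Hence, for the computed $\pE$,
\[
\E\sum_{C\in A_j}(1-p_C)\le\frac{1+2w}u+2w\le\frac{5w}u.
\]

Now remove the conditioning. Lemma~\ref{lem:relax} gives $\E w\le2\theta s$. Averaging over $i$ and $j$, the mean of $\err_C(u)$ over the design and a uniform $C$ is at most $10\theta/u$. By~\eqref{eq:average}, the mean of $\Err_C(\rho)$ is at most $20\theta/\rho$. The mean of $\risk(C)$ is thus at most $20\theta\cdot2^{J+1}\le80\theta/\eps=1/25$. By Markov's inequality, the average risk in the design is at most $3/20$ with probability more than $1/2$.
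\end{proof}

\section{Refuting Semirandom \texorpdfstring{$k$}{k}-XOR}\label{sec:refute}

This section proves Lemma~\ref{lem:relax}. We first note that the lemma implies Theorem~\ref{thm:refute}.

\begin{proof}[Proof of Theorem~\ref{thm:refute} from Lemma~\ref{lem:relax}]
If $m$ is below the threshold, output $1$. Otherwise, let $\cF$ be the union of $n$ independent samples from Lemma~\ref{lem:relax} with parameter $\theta/4$. By Markov's inequality, $\wid(\cH,\cF)\le\theta m/2$ except with probability $2^{-n}$. Changing one $b_C$ changes $\sup_{\PE(\cF)}|\pE\sum_Cb_Cx_C|$ by at most $2$. By McDiarmid's inequality, this supremum is then at most $3\theta m/4$ except with probability $e^{-\theta^2m/32}=e^{-\Omega(n)}$. Approximate it from below by applying Fact~\ref{fact:pe}(3) to $b$ and $-b$, add $1$, and divide by $m$.
\end{proof}

We will use three variants of the Kikuchi graph of~\cite{WAM19}. The following definition covers all of them.

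\begin{definition}[Kikuchi system]
A \emph{Kikuchi system} consists of the following.
\begin{enumerate}[(1)]
\item A finite ground set $\Omega$ with a monomial $\chi_v$ for each $v\in\Omega$. For $S\subseteq\Omega$, put $\chi_S=\prod_{v\in S}\chi_v$.
\item A finite index set $I$, with a nonempty set $\Omega_C\subseteq\Omega$ of size at most $k$ for each $C\in I$.
\item A nonempty set $E$ of \emph{terms}. In a \emph{linear} system, every term is a singleton $\{C\}\subseteq I$. In a \emph{quadratic} system, $I$ is partitioned into groups, and every term is a pair $\{C,C'\}$ from one group with $\Omega_C\cap\Omega_{C'}=\emptyset$. Put $\Omega_e=\bigcup_{C\in e}\Omega_C$.
\item A multigraph $G$ whose vertices are $N\ge2$ subsets of $\Omega$, each of size at most $L$, and whose edges are labeled by terms. For every $e\in E$, the edges labeled $e$ form a matching of exactly $D\ge1$ pairs of the form $\{S,S\sd\Omega_e\}$.
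\end{enumerate}
A linear system has \emph{load} $\Lambda=1$. A quadratic system has load $\Lambda$ if, at every vertex, at most $\Lambda$ members of each group occur in the labels of the incident edges. We put $\omega=N/D$ and
\[
f_\sigma=\sum_{e\in E}\sigma_e\chi_{\Omega_e},\qquad\text{where }\sigma\in\Fits^I\text{ and }\sigma_e=\prod_{C\in e}\sigma_C.
\]
\end{definition}

In both kinds of system, a given index occurs in at most $\Lambda$ labels at a given vertex. The next two lemmas give the two branches of $g$.

\begin{lemma}[Sampled windows]\label{lem:windows}
Given a Kikuchi system and $\theta\in(0,1/2]$, one can sample, in time $\poly(N,2^L,2^k,|E|,n,1/\theta)$, a set of monomials $\cF$ with
\[
\E_\cF\wid(f,\cF)\le6\theta|E|+2^{O(k)}\theta^{-3/2}\sqrt{|E|\,\Lambda L\omega}.
\]
\end{lemma}

\begin{lemma}[The spectral bound]\label{lem:spectral}
Suppose $\cF$ contains $\chi_S$ for every vertex $S$. Then $\wid(f,\cF)=O(\sqrt{|E|\omega\log N})$ for a linear system, and $\wid(f,\cF)=O(\sqrt{|E|\omega\log N}+\Lambda\omega\log N)$ for a quadratic system.
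\end{lemma}

\subsection{Constructing the systems: proof of Lemma~\ref{lem:relax}}

\begin{proof}
Since $g(\theta/c)\le c^8g(\theta)$ for $c\ge1$, it suffices to obtain expected width $2^{O(k)}\theta m$ when $m\ge g(\theta)m_0$. One of the following cases holds, and we define $\Lambda_0$ accordingly:
\[
\text{(I)}\quad m\ge\theta^{-8}m_0,\quad\Lambda_0=\theta^{-5};
\qquad\qquad
\text{(II)}\quad m\ge\theta^{-2}m_0\log n,\quad\Lambda_0=\theta^{-2}\log n.
\]
In both cases $m_0\le m/\Lambda_0\le\theta^2m$. We construct $\poly(m,k)$ systems, each with $L\le2\ell$ and $N\le n^{O(\ell)}$, omitting any that has no terms. We apply Lemma~\ref{lem:windows} to them in case (I), and Lemma~\ref{lem:spectral} in case (II). The set $\cF$ is the union of the resulting sets, together with $1$ and all $x_C$.

Consider a linear system with $|E|\le m$ and
\begin{equation}\label{eq:linear}
\ell\omega\le2^{O(k)}m/\Lambda_0.
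\end{equation}
Its expected width is at most $6\theta m+2^{O(k)}\theta^{-3/2}m/\sqrt{\Lambda_0}$ in case (I), and at most $2^{O(k)}m\sqrt{\log n/\Lambda_0}$ in case (II). Both bounds are $2^{O(k)}\theta m$.

\paragraph{Even $k$.}
Take $\Omega=[n]$, $\chi_v=x_v$, $I=\cH$ and $\Omega_C=C$, with one term for each hyperedge. The vertices are the $\ell$-subsets of $[n]$, and $C$ joins $S$ to $S\sd C$ whenever $|S\cap C|=k/2$. Then $D\ge\binom{n-k}{\ell-k/2}$. Fact~\ref{fact:binom} gives $\ell\omega\le2^km_0$, so~\eqref{eq:linear} holds and we are done.

\paragraph{Odd $k$: the decomposition.}
Let $k=2r+1$. As in~\cite{GKM22,HKM23}, we first remove sets of large codegree. We treat the removed hyperedges with a bipartite Kikuchi graph, an idea from~\cite{JM25}.

For $1\le j\le r+1$, put $\tau_j=\Lambda_0\nu^{r+1-j}$. While some set $Z$ of such a size $j$ lies in more than $\tau_j$ remaining hyperedges, move these hyperedges to $\cH_j$ and call $Z$ their \emph{center}. Then $\cH_j$ has at most $m/\tau_j$ centers. Let $\cH_0$ be what remains. Every $j$-set with $1\le j\le r+1$ lies in at most $\tau_j$ hyperedges of $\cH_0$. It suffices to bound the expected width of each of these $r+2$ parts by $2^{O(k)}\theta m$.

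\paragraph{The part $\cH_j$, for $j\ge1$.}
Let $h=\lfloor\ell/k\rfloor\ge\ell/(2k)$. The ground set consists of the $n$ variables and $p$ further elements. There is one such element for each center $Z$, with monomial $x_Z$, and there are $2h$ dummies, with monomial $1$. Thus $2h\le p\le\min\{m/\tau_j+2h,\,n^k\}$. For $C\in\cH_j$ with center $Z$, let $\Omega_C$ consist of the element $Z$ and the variables of $C\setminus Z$. Each hyperedge is a term, and $\chi_{\Omega_C}=x_C$.

A left vertex has $h$ of the further elements and $\ell-j+1$ variables. A right vertex has $h-1$ of the further elements and $\ell$ variables. Split $C\setminus Z=Y\sqcup Y'$ with $|Y|=r+1-j$ and $|Y'|=r$. Join each left vertex $S$ that contains the element $Z$, contains $Y$ and avoids $Y'$ to the right vertex $S\sd\Omega_C$. Then $N\le2p^hn^\ell\le2n^{2\ell}$ and $D=\binom{p-1}{h-1}\binom{n-k+j}{\ell-r}$. By Fact~\ref{fact:binom},
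\[
\omega\le\frac ph\,2^k\nu^{r+1-j}+\frac p{p-h+1}\,2^k\nu^r\le2^k\Big(\frac{2km}{\ell\Lambda_0}+4\nu^r\Big).
\]
Since $\ell\nu^r\le m_0$, this gives~\eqref{eq:linear}.

\paragraph{The part $\cH_0$.}
Choose a variable in each $C\in\cH_0$ as its \emph{root}, and let $\bar C$ be the set of its other $2r$ variables. Partition $\cH_0$ into at most $2n$ groups $I_i$, each with a common root and at most $\lceil m/n\rceil\le2m/n$ members. Let $F=\sum\sigma_C\sigma_{C'}x_{\bar C}x_{\bar C'}$, where the sum is over the at most $m^2/n$ unordered pairs that lie in a common group. By Cauchy--Schwarz and Fact~\ref{fact:pe}(1),
\begin{equation}\label{eq:cs}
\Big(\pE\sum_{C\in\cH_0}\sigma_Cx_C\Big)^2\le2n\sum_i\pE\Big[\Big(\sum_{C\in I_i}\sigma_Cx_C\Big)^2\Big]\le2nm+4n\,|\pE F|.
\end{equation}
Label the hyperedges by distinct vectors in $\mathbb F_2^{\lceil\log_2m\rceil}$. There are at most $2m$ linear functionals $\phi$ on this space, and each pair is separated by exactly half of them. So $F=2\E_\phi F_\phi$, where $F_\phi$ keeps the pairs separated by $\phi$. We build a quadratic system for each $F_\phi$. Take $\Omega=[n]\times\{0,1\}$, $\chi_{(v,c)}=x_v$ and $\Omega_C=\bar C\times\{\phi(C)\}$. The vertices are the pairs $(S^0,S^1)$ of $\ell$-subsets of $[n]$, viewed as subsets of $\Omega$.

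Say that $C$ is \emph{active} at an $\ell$-set $S$ if $|S\cap\bar C|=r$. Each $C$ is active at $D_0=\binom{2r}r\binom{n-2r}{\ell-r}$ sets. Let $a_i(S)$ be the number of members of $I_i$ that are active at $S$. We claim that for $C\in I_i$,
\begin{equation}\label{eq:active}
\E[a_i(S)\mid C\text{ is active at }S]\le8^r\Lambda_0\le4^{k-1}\Lambda_0,
\end{equation}
where $S$ is a uniform $\ell$-set. Fix $Y=S\cap\bar C$. The rest of $S$ is a uniform $(\ell-r)$-subset of $[n]\setminus\bar C$. For $X\subseteq Y$, at most $\tau_{|X|+1}=\Lambda_0\nu^{r-|X|}$ hyperedges $C'\in I_i$ have $\bar C'\cap Y=X$, because each of them contains $X$ and the root. For such a $C'$ to be active, $S$ must contain $r-|X|$ elements of $\bar C'\setminus\bar C$. Since $(\ell-r)/(n-2r)\le1/\nu$, this has probability at most $4^r\nu^{-(r-|X|)}$. Summing over the $2^r$ sets $X$ proves~\eqref{eq:active}.

Say that $C\in I_i$ is \emph{usable} at $S$ if it is active there and both $a_i(S)$ and $a_i(S\sd\bar C)$ are at most $4^k\Lambda_0$. The map $S\mapsto S\sd\bar C$ is an involution on the sets where $C$ is active, and it preserves usability. By~\eqref{eq:active} and Markov's inequality, $C$ is usable at $D_0/2$ sets or more.

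Consider a term $\{C,C'\}$ with $\phi(C)=0$ and $\phi(C')=1$. Match $(S^0,S^1)$ with $(S^0\sd\bar C,S^1\sd\bar C')$ whenever $C$ is usable at $S^0$ and $C'$ is usable at $S^1$. Keep exactly $D=\lceil D_0^2/8\rceil$ edges of this matching. The resulting system has load $\Lambda=2\cdot4^k\Lambda_0$. By Fact~\ref{fact:binom},
\[
\ell\omega\le2^{O(k)}\ell\nu^{2r}=2^{O(k)}m_0^2/n.
\]

In case (I), apply Lemma~\ref{lem:windows} with parameter $\theta^2$. In case (II), apply Lemma~\ref{lem:spectral}. The expected width of $F_\phi$ is at most
\[
\frac{6\theta^2m^2+2^{O(k)}\theta^{-11/2}mm_0}{n}
\qquad\text{or}\qquad
2^{O(k)}\,\frac{mm_0\sqrt{\log n}+\theta^{-2}m_0^2\log^2n}{n},
\]
respectively. Both are at most $2^{O(k)}\theta^2m^2/n$. By~\eqref{eq:cs} and Jensen's inequality,
\[
\big(\E_\cF\wid(\cH_0,\cF)\big)^2\le2nm+2^{O(k)}\theta^2m^2\le2^{O(k)}\theta^2m^2,
\]
where the last step uses $n\le m_0\le\theta^2m$.
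\end{proof}

\subsection{The trace and the lifted graph}

The proofs of Lemmas~\ref{lem:windows} and~\ref{lem:spectral} share the following setup. The normalization is from~\cite{HKM23}. The lift, and its analysis by orienting edges, are from~\cite{SH26a}.

Let $d=2D|E|/N=2|E|/\omega$ be the average degree of $G$. Let $\Gamma$ be the diagonal matrix with entries $\Gamma(S)=\deg_G(S)+d$, so that $\tr\Gamma=4D|E|$. For $E'\subseteq E$, let $f'_\sigma$ be the part of $f_\sigma$ with terms in $E'$. Let $A_\sigma$ be the adjacency matrix in which an edge labeled $e$ has weight $\sigma_e$ if $e\in E'$, and weight $0$ otherwise. Put $M_\sigma=\Gamma^{-1/2}A_\sigma\Gamma^{-1/2}$. Note that $\Gamma$ does not depend on $E'$.

Suppose $\cF$ contains $\chi_S$ for every vertex $S$. Then $X=(\pE[\chi_S\chi_{S'}])_{S,S'}$ is positive semidefinite with unit diagonal, and $\langle A_\sigma,X\rangle=2D\,\pE f'_\sigma$. Since $|\langle A_\sigma,X\rangle|\le\|M_\sigma\|\tr\Gamma$, we get, for every integer $q\ge1$,
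\begin{equation}\label{eq:trace}
\wid(f',\cF)\le2|E|\cdot\E_\sigma\|M_\sigma\|\le2|E|\big(\E_\sigma\tr M_\sigma^{2q}\big)^{1/2q}.
\end{equation}

Consider a walk $S_0,\dots,S_{2q}$ with labels $e_1,\dots,e_{2q}\in E'$. Its \emph{weight} is $\prod_{j=0}^{2q-1}\Gamma(S_j)^{-1}$, and its \emph{memory} at time $j$ is $T_j=e_1\sd\cdots\sd e_j\subseteq I$. Call the walk \emph{even} if $T_{2q}=\emptyset$. Even walks are closed, and $\E_\sigma\tr M_\sigma^{2q}$ is their total weight.

Fix $S_0$. For $T\subseteq I$, let $S(T)$ be the symmetric difference of $S_0$ and all the sets $\Omega_C$ with $C\in T$. The vertices of the \emph{lifted graph} are the sets $T$ for which $S(T)$ is a vertex of $G$. It joins $T$ to $T\sd e$ whenever $e\in E'$ labels an edge at $S(T)$. Say that a set of lifted edges is \emph{$\lambda$-bounded} if, for every real vector $u$,
\[
\sum_{\{T,T'\}\text{ in the set}}2|u_Tu_{T'}|\le\lambda\sum_T\Gamma(S(T))\,u_T^2.
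\]

\begin{fact}[cf.~\cite{SH26a}]\label{fact:lift}\mbox{}
\begin{enumerate}[(1)]
\item If the lifted edges inside a vertex set $\cT$ are $\lambda$-bounded, then the even walks from $S_0$ whose memories all lie in $\cT$ have total weight at most $\lambda^{2q}$.
\item If each edge in a set can be assigned to one of its endpoints so that no vertex receives more than $\Delta$ edges, then the set is $\sqrt{\Delta/d}$-bounded.
\end{enumerate}
\end{fact}
\begin{proof}
For (1), we may assume $\emptyset\in\cT$. Consider the adjacency matrix on $\cT$ with edge weights $(\Gamma(S(T))\Gamma(S(T')))^{-1/2}$. It has norm at most $\lambda$, and the total weight in question is the $(\emptyset,\emptyset)$ entry of its $2q$-th power.

For (2), let $\alpha=\sqrt{d/\Delta}$. For an edge assigned to $T$, use $2|u_Tu_{T'}|\le\alpha u_T^2+u_{T'}^2/\alpha$. The total coefficient of $u_T^2$ is at most $\alpha\Delta+\deg_G(S(T))/\alpha=\sqrt{\Delta/d}\;\Gamma(S(T))$.
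\end{proof}

\subsection{Sampling the dense sets: proof of Lemma~\ref{lem:windows}}

\begin{proof}
Set
\[
t=\theta^{-2},\qquad\kappa=2^k\theta^{-1/2},\qquad q=\Big\lceil\frac{\log N}{2\log\kappa}\Big\rceil,\qquad\beta=\Big(\frac\theta\kappa\Big)^{2q},\qquad R=\Big\lceil\frac{|E|+\log(1/\theta)}\beta\Big\rceil.
\]
Then $N\le\kappa^{2q}\le N\kappa^2$. The \emph{window} of a walk $S_0,\dots,S_{2q}$ is $\bigcup_jS_j\subseteq\Omega$. It has at most $L+4kq$ elements. A \emph{random walk} starts at a uniform vertex of $G$ and takes $2q$ steps, each along a uniform incident edge. It stays in place at an isolated vertex.

\paragraph{The construction.}
Sample $R$ independent random walks, and let $U_1,\dots,U_R$ be their windows. Let $\cF$ consist of the monomials $\chi_S$ for all vertices $S$ and for all subsets $S$ of each $U_j$. We have $1/\beta\le\kappa^{6q}\le(N\kappa^2)^3$ and $2^{|U_j|}\le2^L\kappa^{4q}\le2^L(N\kappa^2)^2$. This gives the claimed running time. The rest of the proof is analysis only.

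For $E'\subseteq E$ and $W\subseteq\Omega$, let $I(E',W)$ be the union of the terms $e\in E'$ with $\Omega_e\subseteq W$. Call $U\subseteq\Omega$ \emph{sparse} for $E'$ if $|I(E',W)|\le t|W|$ for all $W\subseteq U$. Subsets of sparse sets are sparse.

Call the sample \emph{representative} if the following holds for every $E'\subseteq E$: if all of $U_1,\dots,U_R$ are sparse for $E'$, then the window of a random walk is sparse for $E'$ with probability at least $1-\beta$. By a union bound over $E'$, the sample fails to be representative with probability at most $2^{|E|}e^{-\beta R}\le\theta$. The width is always at most $|E|$, by Fact~\ref{fact:pe}(1). So this event contributes at most $\theta|E|$ to the expectation. From now on, fix a representative sample.

\paragraph{Removing the dense parts.}
Start with $E'=E$. While some $U_j$ is not sparse for $E'$, choose $W\subseteq U_j$ with $|I(E',W)|>t|W|$. This $W$ is nonempty. Greedily choose terms $e_1,\dots,e_h\in E'$ with $\Omega_{e_i}\subseteq W$, each containing an index that is in no earlier one, until they cover $I(E',W)$. Then $h>t|W|/2$. Delete this batch of terms from $E'$. The process does not depend on $\sigma$.

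Within a batch, the signs $\sigma_{e_1},\dots,\sigma_{e_h}$ are independent and uniform. The polynomial $\sum_i\sigma_{e_i}\chi_{\Omega_{e_i}}$ lies in the span of the group $\{\chi_S:S\subseteq W\}\subseteq\cF$. It depends on $x$ only through the $|W|$ signs $\chi_v(x)$, for $v\in W$. By Fact~\ref{fact:pe}(2), its width is at most
\[
\sqrt{2h\log(2^{|W|+1})}\le\sqrt{2h|W|\log4}\le3h/\sqrt t=3\theta h.
\]
Width is subadditive, so all deleted terms together have width at most $3\theta|E|$.

Let $E'$ be the set of remaining terms. From now on, ``sparse'' refers to this $E'$. All the $U_j$ are sparse.

\paragraph{Walks whose window is not sparse.}
The weight of a walk is at most $\prod_{j=0}^{2q-1}\deg_G(S_j)^{-1}$, which is $N$ times its probability as a random walk. Since the sample is representative, the walks whose window is not sparse have total weight at most $N\beta$.

\paragraph{Walks whose window is sparse.}
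We adapt the orientation of~\cite{SH26a}, using sparsity in place of their girth hypothesis. Fix $S_0$, and let
\[
U(T)=S_0\cup\bigcup_{C\in T}\Omega_C\ \supseteq\ S(T).
\]
Let $\cT$ be the set of lifted vertices $T$ for which $U(T)$ is sparse. Along any walk, $U(T_j)$ is contained in the window. So a walk with a sparse window has all its memories in $\cT$.

For each sparse $U$, fix an order in which to delete its elements, as follows. If $W\ne\emptyset$ is what remains of $U$, then $\sum_{C\in I(E',W)}|\Omega_C|\le kt|W|$. So some $v\in W$ lies in $\Omega_C$ for at most $kt$ indices $C\in I(E',W)$. Let $I_U(v)$ be the set of these indices, and delete $v$.

Now assign each lifted edge $\{T,T'\}$ inside $\cT$, where $T'=T\sd e$, to an endpoint.
\begin{enumerate}[(1)]
\item \emph{Suppose $U(T)\ne U(T')$.} Name the endpoints so that there is some $v\in U(T)\setminus U(T')$, and assign the edge to $T$. We have $v\notin S_0$, and every $C\in T$ with $v\in\Omega_C$ lies in $T\setminus T'\subseteq e$. The sets $\Omega_C$ for $C\in e$ are disjoint, so exactly one $C\in T$ has $v\in\Omega_C$. Hence $v\in S(T)$. Given $T$, there are at most $L$ choices of $v$. Each determines $C$, which lies in at most $\Lambda$ labels at $S(T)$. So $T$ receives at most $L\Lambda$ edges of this kind.
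\item \emph{Suppose $U(T)=U(T')=U$.} Then $\Omega_e=S(T)\sd S(T')\subseteq U$. Let $v$ be the first element of $\Omega_e$ to be deleted from $U$. Then $e$ contains a member of $I_U(v)$. Exactly one of $S(T)$ and $S(T')$ contains $v$, and we assign the edge to that endpoint. A vertex $T$ determines $U$. There are then at most $L$ choices of $v\in S(T)$, at most $kt$ choices of an index in $I_U(v)$, and at most $\Lambda$ labels containing that index. So $T$ receives at most $ktL\Lambda$ edges of this kind.
\end{enumerate}
Thus no vertex receives more than $\Delta=2ktL\Lambda$ edges. By Fact~\ref{fact:lift}, the even walks from $S_0$ with a sparse window have total weight at most $(\Delta/d)^q$.

\paragraph{Conclusion.}
We have shown that $\E_\sigma\tr M_\sigma^{2q}\le N(\Delta/d)^q+N\beta$. By~\eqref{eq:trace} and $N^{1/2q}\le\kappa$,
\[
\wid(f',\cF)\le2|E|\big(\kappa\sqrt{\Delta/d}+\theta\big)=2\theta|E|+2^{k+1}\sqrt k\,\theta^{-3/2}\sqrt{|E|\,\Lambda L\omega}.
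\]
Adding $3\theta|E|$ for the deleted terms and $\theta|E|$ for samples that are not representative gives the lemma.
\end{proof}

\subsection{The spectral bound: proof of Lemma~\ref{lem:spectral}}

\begin{proof}
Take $E'=E$ and $q=\lceil\log N\rceil$. Every memory of an even walk lies in $\cT=\{T:|T|\le2q\}$. If the edges inside $\cT$ are $\lambda$-bounded for every $S_0$, then~\eqref{eq:trace} and Fact~\ref{fact:lift}(1) give $\wid(f,\cF)\le4|E|\lambda$.

In a linear system, assign each edge to its larger endpoint. A vertex $T$ receives at most $|T|\le2q$ edges, so we may take $\lambda=\sqrt{2q/d}$. This is the bound of~\cite{HKM23}.

In a quadratic system, consider an edge $\{T,T'\}$ whose label $e$ lies in the group $I_i$. Write $a=|T\cap I_i|$ and $a'=|T'\cap I_i|$, with $a\le a'$. There are three kinds of edges.
\begin{enumerate}[(1)]
\item \emph{$a=0$ and $a'=2$.} Assign the edge to $T'$. Since $e=T'\cap I_i$, each vertex receives at most $q$ edges. These edges are $\sqrt{q/d}$-bounded.
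\item \emph{$a=a'$.} Each endpoint contains a member of $e$, so each vertex meets at most $2q\Lambda$ such edges. Use $2|u_Tu_{T'}|\le u_T^2+u_{T'}^2$ and $\Gamma(S)\ge d$. These edges are $(2q\Lambda/d)$-bounded.
\item \emph{$a\ge1$ and $a'=a+2$.} Use $2|u_Tu_{T'}|\le(a'/\Lambda)u_T^2+(\Lambda/a')u_{T'}^2$. A vertex with $c\ge1$ indices in $I_i$ is the smaller endpoint of at most $\Lambda^2/2$ such edges from this group, and the larger endpoint of at most $c^2/2$. Its total coefficient from this group is at most $\Lambda(c+2)/2+\Lambda c/2\le2\Lambda c$. Summing over the groups shows that these edges are $(4q\Lambda/d)$-bounded.
\end{enumerate}
So we may take $\lambda=\sqrt{q/d}+6q\Lambda/d$. Substituting $d=2|E|/\omega$ proves both claims.
\end{proof}

\appendix
\section{Proofs of Auxiliary Statements}

\subsection{Proof of Corollary~\ref{cor:random}}

\begin{proof}
Apply Theorem~\ref{thm:xor}, with $\zeta=n^{-10}$, to the first $m_1=2^{O(k)}g(\eps)m_0\log(n/\eps)$ equations. Since $\log m_1=O(k\log(n/\eps))$, we can choose the constant so that $|\cB|\le m_1/100$. Gaussian elimination gives $\widehat x$ with $\widehat x_C=x^*_C$ on at least $99\%$ of these tuples.

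For fixed $x$ and uniform $C\in[n]^k$, the mean of $x_Cx^*_C$ is $(\langle x,x^*\rangle/n)^k$. By Hoeffding's inequality and a union bound, with probability $1-e^{-\Omega(n)}$ the empirical mean over the $m_1$ tuples is within $0.1$ of this for all $2^n$ assignments $x$. Hence $\alpha=\langle\widehat x,x^*\rangle/n$ satisfies $|\alpha|^{k-1}\ge\alpha^k\ge0.88$.

We finish with a majority vote on fresh equations, as in~\cite{BHLM25}. For a fresh tuple $C=(i,i_2,\dots,i_k)$ with first entry $i$, the sign $b_C\widehat x_{i_2}\cdots\widehat x_{i_k}$ has mean $2\eps\alpha^{k-1}x_i^*$. With $O(\eps^{-2}n\log n)$ fresh equations, Chernoff bounds show that the majority equals $\sgn(\alpha^{k-1})\,x_i^*$ for every $i$, with probability $1-1/\poly(n)$. For odd $k$, we have $\sgn(\alpha^{k-1})=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:log}}

\begin{proof}
For $c\in\Fits$, let $\mu_c$ be the law of $R$ independent signs, each equal to $c$ with probability $2/3$. Pointwise, $\mu_{-c}\le2^R\mu_c\le\frac{1-\eta}\eta\mu_c$. Therefore
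\[
\pi_c:=\frac{(1-\eta)\mu_c-\eta\mu_{-c}}{1-2\eta}
\]
is a probability distribution on $2^R\le1/\eta$ points. Replace each $b_C$ by an independent sample from $\pi_{b_C}$. If $x_C^*=c$, the result has law $(1-\eta)\pi_c+\eta\pi_{-c}=\mu_c$, as required.
\end{proof}

\end{document}
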